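\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\Fix}{Fix}

\newtheorem{thmA}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\title{Meridional rank bounds the bridge number of hyperbolic knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the bridge number of a hyperbolic knot in $S^3$ is bounded above by a function of the number of meridians needed to generate its group. This establishes, for hyperbolic knots, a coarse form of the Meridional Rank Conjecture of Cappell and Shaneson. We also show that the closed geodesics of the knot complement that are short in terms of the meridional rank form an unlink.
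\end{abstract}

\maketitle

\section{Introduction}

This article compares two measures of the complexity of a knot $K\subset S^3$. The \emph{bridge number} $b(K)$ is the least number of local maxima of the height function on a knot isotopic to $K$. The \emph{meridional rank} $w(K)$ is the least number of meridians that generate $\pi_1(S^3-K)$. The meridians at the maxima generate, so $w(K)\le b(K)$. Cappell and Shaneson asked whether equality always holds \cite[Problem 1.11]{Kir}. This is now known as the Meridional Rank Conjecture.

Boileau and Zimmermann \cite{BZ89} proved that $w(K)=2$ implies $b(K)=2$. Boileau, Jang, and Weidmann \cite{BJW} treated $w(K)=3$ when the double branched cover is a graph manifold. Equality is also known for various families, such as torus knots \cite{RZ}, Montesinos knots \cite{BZ85}, and knots with suitable Coxeter quotients \cite{BBK}. It holds for all knots if one only allows generating sets that can be certified by Wirtinger relations in a diagram \cite{BKVV}. To our knowledge, however, it was open whether the meridional rank gives any upper bound on the bridge number, even for hyperbolic knots with $w(K)=3$. We prove such a bound.

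\begin{thmA}\label{thm:main1}
There is a function $F:\mb{N}\to\mb{N}$ such that every hyperbolic knot $K\subset S^3$ satisfies
\[
w(K)\le b(K)\le F(w(K)).
\]
\end{thmA}

The theorem does not give the conjectured equality, and we do not estimate $F$. By \cite{RZ} it extends to torus knots. Satellite knots are not treated here. One immediate consequence is that if the group of a knot $K'$ surjects onto the group of a hyperbolic knot $K$, taking meridians to meridians, then $b(K)$ is bounded in terms of $b(K')$.

The closest general result is the theorem of Biringer and Souto \cite{BS} bounding the Heegaard genus of a hyperbolic 3-manifold in terms of its rank and injectivity radius. Our problem differs in two ways. We make no assumption on short geodesics, and we have to produce spheres. A bound on the Heegaard genus would not suffice, since hyperbolic knots of tunnel number one can have arbitrarily large bridge number \cite{MMS}.

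Short geodesics are controlled by our second result, which is in the spirit of Otal's unknotting theorem \cite{Ota}.

\begin{thmA}\label{thm:main2}
For every $w$ there is $\epsilon>0$ such that the following holds. If $K$ is a hyperbolic knot of meridional rank $w$, then the primitive closed geodesics of $S^3-K$ of length less than $\epsilon$ form an unlink in $S^3$.
\end{thmA}

\subsection*{On the proof}
The starting point is the strategy that Viaggi \cite{Via}, building on work with Feller and Sisto, uses to bound lengths in terms of subsurface projections. One drills a link, estimates the convex core of a covering of the drilled manifold, and carries the estimate back to the filled manifold.

We apply this to subgroups generated by meridians of $K$. After drilling enough geodesics, such a subgroup is geometrically finite. The boundary of its convex hull has bounded area, and it becomes a union of singular spheres once the meridians are capped off. Filling a geodesic that the hull does not touch leaves the hull unchanged. By filling a few geodesics at a time we can therefore stop the hull halfway through any large family of well separated geodesics. Together with a tower argument, this gives embedded spheres of bounded complexity that split any large subset of the thick part (Theorem \ref{thm:balanced}). From these we build a decomposition of $(S^3,K)$ into simple pieces.

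Several tools are adapted from elsewhere. Lemma \ref{lem:chain} is a version of the carrier graph arguments of White \cite{Whi}, Kapovich and Weidmann \cite{KW}, Souto \cite{Sou}, and Biringer and Souto \cite{BS}. The area estimate follows Kleiner \cite{Kle}. Lemma \ref{lem:tower} is Papakyriakopoulos' tower with a count of intersections, as in \cite{MY,JR}. Lemma \ref{lem:count} is an accessibility argument in the line of Linnell \cite{Lin}, Weidmann \cite{Wei}, and Hill \cite{Hil}. Proposition \ref{pro:thin} uses thin position \cite{ST,HS} much as in \cite{dMPSS}.

\subsection*{Organization of the article}
Sections \ref{sec:geom} and \ref{sec:top} collect the geometric and topological preliminaries. Section \ref{sec:hull} studies convex hulls in drilled manifolds. These are used in Section \ref{sec:unlink} to prove Theorem \ref{thm:main2} and in Section \ref{sec:balanced} to find the splitting spheres. Theorem \ref{thm:main1} is proved in Section \ref{sec:proof}.

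\section{Geometry of hyperbolic knot complements}\label{sec:geom}

Throughout, $K$ is a hyperbolic knot, $M=S^3-K=\mb{H}^3/\Gamma$, and $w=w(K)$. The letter $C$ denotes universal constants and $N_r(\cdot)$ is the closed $r$-neighborhood. After fixing a triangulation of the thick part, we prove two facts.
\begin{itemize}
\item Any large set of vertices is connected to many well separated closed geodesics (Lemma \ref{lem:link}).
\item A shortest system of meridional generators can be built edge by edge, staying close to the convex hulls of what was built before (Lemma \ref{lem:chain}).
\end{itemize}

\subsection{The thick part}
Fix a Margulis constant. Take the cusp neighborhood of $M$ and the Margulis tubes of radius at least $2$, and shrink each of them by distance $1$. We call the shrunken Margulis tubes simply \emph{tubes}. Let $\mb{T}_K$ be the solid torus formed by $K$ and the shrunken cusp. By the $2\pi$-theorem, the meridian has length at most $2\pi$ on $\partial\mb{T}_K$.

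Let $X$ be the closure of the complement of all these solid tori. It has uniformly bounded geometry. So, as in the J{\o}rgensen--Thurston theorem, it has a triangulation of uniformly bounded valence whose simplices have diameter at most $1$ and are uniformly bilipschitz to standard ones. Let $G$ be the 1-skeleton and $V$ the vertex set. For $Z\subset V$ let $\delta Z$ be the set of edges with exactly one endpoint in $Z$. We use two standard properties.
\begin{itemize}
\item[(G1)] For every $R$ there is $c(R)$ such that an $R$-ball of $M$ contains at most $c(R)$ vertices, two vertices at distance at most $R$ are joined by a path of at most $c(R)$ edges, and the injectivity radius on $N_R(V)$ is at least $1/c(R)$.
\item[(G2)] There is a random diffeomorphism $\psi$ of $S^3$, supported in $N_1(X)$ and moving points by at most $1$, with the following property. For every $C^1$ map $f$ of a surface to $M$, the map $\psi f$ is almost surely transverse to $G$, and the expected number of intersections is at most $C$ times the area of $f$ over $N_1(X)$.
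\end{itemize}
For the paths in (G1), push a geodesic out of the tubes and the cusp. For (G2), cover $X$ by small balls with bounded multiplicity and compose random small translations in these balls.

\subsection{Markers}
We first find closed geodesics in large sets with small boundary. The count of cycles at the end is the one of Erd\H{o}s and P\'osa.

\begin{lem}\label{lem:supply}
There is a universal $\rho\ge1$ such that the following holds. Call \emph{marker} a primitive closed geodesic contained in $N_\rho(V)$. For all $a,n,D$ there is $v$ such that, if $Z\subset V$ has $|\delta Z|\le a$ and $|Z|\ge v$, then there are $n$ markers at distance more than $D$ from each other and from $V-Z$.
\end{lem}

\begin{proof}
We choose universal constants $s,\theta,T$ in this order, and then $D'$ large compared to $D+T$. Let $Z'$ be the set of vertices at distance more than $D'$ from $V-Z$. By (G1), for $v$ large we have $|Z'|\ge|Z|/2$. So the unit vectors based in $N_1(Z')$ have Liouville measure at least $2c_0|Z|$, with $c_0>0$ universal.

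Flow these vectors for time $T$. An endpoint outside $X$ projects radially to a point of $\partial X$ within distance $1$ of $Z$. Hence the endpoints at distance more than $s$ from $X$ lie in a set of volume at most $Ce^{-2s}|Z|$. The flow preserves the measure. So, for a universal $s$, the vectors whose endpoint is within $s+1$ of $Z$ have measure at least $c_0|Z|$. For each of them, move both ends of the flow segment to nearest vertices. This gives a geodesic arc with endpoints in $Z$ and length within $s+2$ of $T$.

Fix a vertex and a direction at it. If $T$ is large in terms of $\theta$, the vectors whose arc starts at this vertex within angle $\theta$ of this direction have measure at most $C\theta^2$, because visual measures at nearby points of $\mb{H}^3$ are comparable. By invariance of the measure, the same holds for terminal directions.

Choose a maximal family of our arcs such that two arcs with the same initial vertex, or with the same terminal vertex, make an angle at least $\theta$ there. By maximality it has at least $c_0|Z|/2C\theta^2$ members. We choose $\theta$ so that this is at least $6|Z|$. View the family as a bipartite graph on two copies of $Z$. Its valence is universally bounded.

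Every subgraph with at least $4|Z|$ edges contains a subgraph of minimal valence at least $3$, and hence a cycle with $O(\log|Z|)$ edges. The cycle is a closed broken geodesic with angles at least $\theta$. For $T$ large it is at universally bounded Hausdorff distance from a closed geodesic. This determines $\rho$ and gives a marker, which is far from $V-Z$ by the choice of $D'$. Now discard all arcs passing within $D'$ of this marker. There are $O_{D'}(\log|Z|)$ of them, so for $v$ large we can repeat the construction $n$ times.
\end{proof}

\begin{lem}\label{lem:link}
For all $n,D$ there is $s$ such that the following holds for every $S\subset V$ with $|S|\ge s$. There are markers $\ell_1,\dots,\ell_n$ at distance more than $D$ from each other, and $n$ edge-disjoint paths in $G$ starting at distinct vertices of $S$, such that the $i$-th path ends within distance $\rho$ of $\ell_i$.
\end{lem}

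\begin{proof}
We may assume $D>2\rho$. Let $\mc{L}$ be a family of markers at mutual distance more than $D$, of maximal cardinality. For $\ell\in\mc{L}$ let $V(\ell)=V\cap N_\rho(\ell)$. These sets are disjoint. Pick one vertex in each and call it an anchor.

If the paths do not exist, Menger's theorem gives $Z\subset V$ such that $|S-Z|$, $|\delta Z|$, and the number of anchors in $Z$ are all less than $n$. If $V(\ell)$ meets both $Z$ and $V-Z$, then by (G1) and the connectedness of $\ell$ it comes within bounded distance of $\delta Z$. Hence $V(\ell)$ meets $Z$ for at most $Cn$ members of $\mc{L}$. The other members lie in $N_\rho(V-Z)$. For $s$ large, Lemma \ref{lem:supply} gives more than $Cn$ markers at distance more than $D+\rho$ from each other and from $V-Z$. Exchanging these for the former ones contradicts maximality.
\end{proof}

\subsection{Carriers}

\begin{dfn}[Meridional Graph]
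A \emph{meridional graph} $U$ is a finite tree with at most $w$ loops attached at its vertices, together with a map to $M$. Each loop must map to a geodesic loop in the cusp, based on $\partial\mb{T}_K$ and representing the meridian. We say that $U$ is \emph{straight} if it has at most $2w$ vertices and its edges are geodesic. It is a \emph{carrier} if $\pi_1(U)\to\Gamma$ is onto.
\end{dfn}

Carriers exist by the definition of $w$. Leaves and bivalent vertices without loops can be removed, and then fewer than $2w$ vertices remain. So by Arzel\`a--Ascoli there is a carrier of minimal length, and we can take it to be straight.

For a meridional graph $U$, let $H(U)<\Gamma$ be the image of $\pi_1(U)$. Let $\tilde C(U)\subset\mb{H}^3$ be the closed convex hull of the corresponding lift of $U$.

\begin{lem}\label{lem:chain}
There is a universal $c$ such that the following holds. Let $Y$ be a proper subgraph of a minimal carrier that contains all vertices and loops. Then some edge outside $Y$, joining components $U_1,U_2$ of $Y$, lifts to a concatenation $e_1e_0e_2$ such that:
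\begin{enumerate}
\item $e_0$ has length at most $c$.
\item For $i=1,2$ we have $e_i\subset N_c(\tilde C(U_i)\cup\sigma_i)$. Here $\sigma_i$ is empty or is a geodesic segment whose points are all moved at most $1$ by one non-trivial element of $H(U_i)$.
\item For every $R$, the part of the projection of $\sigma_i$ lying in $N_R(V)$ is covered by two balls whose radius depends only on $R$.
\end{enumerate}
\end{lem}

\begin{proof}
The $\Gamma$-covering of the carrier is a connected graph that maps equivariantly to $\mb{H}^3$. Let $W$ be a component of the preimage of $Y$, with stabilizer $H_W$. Let $Q_W$ be the closed convex hull of $W$ and of the sets
\[
\Theta_\gamma=\{x\mid d(x,\gamma x)\le1\},\qquad 1\neq\gamma\in H_W.
\]
An edge from $W$ to $W'$ has an initial segment in $N_1(Q_W)$ and a terminal segment in $N_1(Q_{W'})$. Call the rest its \emph{free part}.

\textbf{Property (2).} Each non-empty $\Theta_\gamma$ is convex and meets the hull of $W$. So $Q_W$ lies in a uniform neighborhood of the union of that hull and the sets $\Theta_\gamma$. By thinness of triangles, the initial and terminal segments satisfy (2).

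\textbf{Property (3).} Let $\eta$ be a lower bound for the injectivity radius on $N_R(V)$. If $\gamma$ has translation length at least $\eta$, then $\Theta_\gamma$ projects to a set of bounded diameter. Otherwise $\Theta_\gamma$ lies in a bounded neighborhood of the convex set $\{d(x,\gamma x)\le3\eta/2\}$. Along a segment in $\Theta_\gamma$, the displacement is then less than $2\eta$ outside bounded neighborhoods of the two endpoints.

\textbf{Property (1).} Suppose that all free parts have length at least $6s$, where $s$ is a large universal constant. Let $e\ne e'$ be edges leaving $W$. Along their free parts, the distance from $Q_W$ grows with slope at least $\tanh1>1/2$.

We claim that points $x\in e$ and $x'\in e'$ of the free parts satisfy $d(x,x')\ge1/10$. Suppose not. If $e'=\gamma e$, then $\gamma\in H_W$, and the slope bound gives $d(\gamma x,x')\le1/5$. So $x\in\Theta_\gamma$, which is absurd. Otherwise $e,e'$ cover different edges of the carrier. Replace the part of $e$ between $W$ and $x$ by the segment $[x',x]$, equivariantly. The covering graph stays connected, and the quotient is again a tree with loops. It is a shorter carrier, a contradiction.

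Let $z,z'$ be the first points and $m,m'$ the midpoints of the two free parts. Let $J\subset[z,m]$ consist of the points at distance between $s$ and $2s$ from $m$. Each point of $J$ is within distance $2$ of one of the other sides of the quadrilateral $zmm'z'$. It is far from $[z,z']\subset N_1(Q_W)$. If all of $J$ were within distance $2$ of $[z',m']$, its midpoint would violate the claim. So $J$ comes within distance $2$ of $[m,m']$. Thus $[m,m']$ is long and makes a small angle with $[m,z]$ at $m$, and likewise at $m'$.

Collapse each component $W$ to a point. A cycle in the resulting graph would give a closed polygon in $\mb{H}^3$ with long sides and angles close to $\pi$, which does not exist. So the graph is a tree, on which $\Gamma$ acts with trivial edge stabilizers. Since $\Gamma$ is freely indecomposable and not cyclic, it fixes a vertex $W$. But then $Q_W=\mb{H}^3$ and the edges at $W$ have no free part.
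\end{proof}

\section{Spheres and bridge number}\label{sec:top}

This section is topological. We explain how to pass from singular spheres to embedded ones (Lemma \ref{lem:tower}), and how to bound $b(K)$ from a decomposition into an arbitrary number of simple pieces (Proposition \ref{pro:thin}).

\subsection{Weight and degree}

\begin{dfn}[Weight and Degree]
Maps of surfaces to $S^3$ are taken to avoid $V$ and to be transverse to $G\cup K$. The \emph{weight} $|f|$ of such a map is the number of points in $f^{-1}(G\cup K)$. A \emph{singular sphere} is a map $f:S^2\to S^3$. Its \emph{degree} $\deg_f$ is the winding number function on the complement of the image. It is defined up to an additive constant.
\end{dfn}

\begin{lem}\label{lem:tower}
Let $f$ be a singular sphere with $\deg_f(x)\ne\deg_f(y)$. Then every neighborhood of the image of $f$ contains an embedded sphere of weight at most $|f|$ that separates $x$ from $y$. In particular, we can take it to meet only edges of $G$ met by $f$.
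\end{lem}

\begin{proof}
Call a 2-cycle in $S^3-\{x,y\}$ \emph{good} if it is not null-homologous. Put $f$ in general position and build the usual tower of regular neighborhoods and double coverings \cite[Chapter 4]{Hem}. The top neighborhood $N$ has $H_1(N;\mb{Z}/2)=0$. So $\partial N$ consists of spheres, and these generate $H_2(N;\mb{Z})$. One of them therefore has good image.

The preimage of $G\cup K$ in $N$ consists of $|f|$ arcs, each crossing the lift of $f$ once. The ends of such an arc lie on different components of $\partial N$, since otherwise it would close up to a loop meeting a 2-cycle once. So our boundary sphere has weight at most $|f|$.

It remains to descend one step of the tower. An embedded sphere projects to a sphere whose only singularities are disjoint double curves. By orientability, a double curve has two preimages. They cut the sphere into discs $D,D'$ and an annulus $A$. The two ways of resolving the double curve give the sphere $D\cup D'$ and the sphere obtained by exchanging $D$ and $D'$. Both have fewer double curves and no larger weight.

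Write the original cycle as $D+A+D'$. If $\partial D=\partial D'$, the second sphere represents the same cycle. If $\partial D=-\partial D'$, the two spheres represent $D+D'$ and $A-D-D'$. In both cases one of them is good, and we conclude by induction.
\end{proof}

\subsection{Counting incompressible spheres}
A \emph{system} is a finite family of disjoint embedded spheres transverse to $K$. Its \emph{pieces} are the closures of the complementary components. A piece $P$ is a \emph{product} if $(P,P\cap K)\cong(S^2,\text{points})\times[0,1]$. The points in which a surface meets $K$ are its \emph{punctures}.

\begin{lem}\label{lem:count}
Consider a system whose spheres have between $4$ and $q$ punctures and are incompressible in $M$. If no piece is a product, there are at most $2^qw$ pieces.
\end{lem}

\begin{proof}
We work in the exterior of $K$, where the spheres become planar surfaces. Let $T$ be the Bass--Serre tree. Each edge $\varepsilon$ corresponds to a lift $\tilde F_\varepsilon$ of one of these surfaces, with stabilizer $\Gamma_\varepsilon$. For $A<\Gamma$ let $\Fix(A)$ be the set of edges fixed by $A$.

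\textbf{Step 1: chains of non-empty fixed sets have at most $q$ terms.} Let $A$ be the pointwise stabilizer of a set of edges containing $\varepsilon$. Give $F=\tilde F_\varepsilon/\Gamma_\varepsilon$ a hyperbolic metric with geodesic boundary. Let $\gamma\in\Gamma_\varepsilon-A$, and let $\varepsilon'$ be an edge of the set with $\gamma\varepsilon'\neq\varepsilon'$.

The axes of $\alpha\in A$ and $\beta\in\gamma A\gamma^{-1}$ cannot cross in $\tilde F_\varepsilon$. Indeed, take an $\alpha$-equivariant strip from the axis of $\alpha$ to $\tilde F_{\varepsilon'}$, following the path from $\varepsilon$ to $\varepsilon'$. Take similarly a $\beta$-equivariant strip ending on $\tilde F_{\gamma\varepsilon'}$. Neither strip meets the far end of the other. If the axes crossed, then $\langle\alpha\rangle\cap\langle\beta\rangle=1$, so the strips would have compact intersection. In general position it would be a compact 1-manifold with exactly one boundary point.

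If $A$ is not cyclic, it follows that the interior of its convex core embeds in $F$. So $A$ is the group of a connected subsurface with geodesic boundary. As $F$ is planar, a proper inclusion of such subsurfaces changes the Euler characteristic. Hence a chain contains at most $q-2$ non-cyclic groups.

If $A$ is infinite cyclic, it is maximal cyclic in $\Gamma_\varepsilon$. Otherwise we could choose $\gamma$ so that the $\langle\gamma\rangle$-orbit of $\varepsilon'$ has finite size $m>1$. Consider the quotient by $\gamma$ of the region between $\tilde F_\varepsilon$ and the surfaces $\gamma^i\tilde F_{\varepsilon'}$. Its boundary contains disjoint simple curves representing $\gamma$ and $\gamma^m$. A relative compact core \cite{McC} containing them is a solid torus, so the curves are parallel and $m=1$. This proves Step 1.

\textbf{Step 2: a weight on subgroups.} Put $\varphi(A)=0$ if $\Fix(A)=\emptyset$. Otherwise put $\varphi(A)=2^{-h}$, where $h\le q-1$ is the length of the longest strictly increasing chain of fixed sets starting at $\Fix(A)$. Thus $\varphi(1)=1$, and $\varphi$ is at least halved whenever the fixed set shrinks. For $A<A'$ and any $B$ we have
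\begin{equation}\label{eq:phi}
\varphi(A')+\varphi(\langle A,B\rangle)\le\varphi(A)+\varphi(\langle A',B\rangle).
\end{equation}
Indeed, equality holds if $A'$ or $\langle A,B\rangle$ has the same fixed set as $A$. Otherwise both terms on the left are at most $\varphi(A)/2$.

\textbf{Step 3: folding.} For a cocompact $\Gamma$-graph put
\[
\Phi=\sum_{\text{edge orbits}}\varphi(\Gamma_e)-\sum_{\text{vertex orbits}}\varphi(\Gamma_v).
\]
A subdivided Cayley graph on $w$ generators has $\Phi=w-1$ and maps equivariantly to $T$, taking edges to edges. Since $T/\Gamma$ is a tree, adjacent vertices lie in different orbits. A fold equivariantly identifies edges $e=[x,y]$ and $e'=[x,y']$ with the same image. There are three cases.
\begin{itemize}
\item If $e'=ge$, the fold adjoins $g$ to $\Gamma_e$ and to $\Gamma_y$. Then $\Phi$ does not increase, by \eqref{eq:phi}.
\item If $y,y'$ lie in different orbits, it joins $\Gamma_e$ with $\Gamma_{e'}$ and $\Gamma_y$ with $\Gamma_{y'}$. Then $\Phi$ does not increase, by two applications of \eqref{eq:phi}.
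\item Otherwise $\Phi$ changes by at most $\varphi(\langle\Gamma_e,\Gamma_{e'}\rangle)-\varphi(\Gamma_{e'})+\varphi(\Gamma_y)-\varphi(\Gamma_e)\le0$.
\end{itemize}
Any two vertices or edges with the same image are identified after finitely many folds. Stabilizers in $T$ are finitely generated, so finitely many folds make the map injective.

Suppose that the group of a piece fixes an edge. Then the exterior of $K$ in the piece is $F\times[0,1]$, where $F=F\times\{0\}$ is one of our surfaces \cite[Theorem 10.2]{Hem}. The rest of its boundary is connected and planar, and consists of other surfaces of the system and annuli around $K$. With no other surface, $F$ would be an annulus. With exactly one, the piece would be a product. So the piece has at least three boundary spheres.

In particular the leaves of $T/\Gamma$ have groups fixing no edge. Hence $T$ is minimal, the folded graph is $T$, and $\Phi(T)\le w-1$. Now share each edge term of $\Phi(T)$ equally between the two endpoints. An edge term is at least $2^{1-q}$ and at least each adjacent vertex term. By the previous paragraph, every piece then contributes at least $2^{-q}$.
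\end{proof}

\subsection{Thin position}

\begin{dfn}[Bridge Sphere]
A \emph{compression body} on a punctured sphere $\Sigma$ is obtained from $\Sigma\times[0,1]$, with its vertical arcs, in two steps. First attach 2-handles to $\Sigma\times\{1\}$ away from the arcs. Then fill some of the resulting spheres with \emph{trivial balls}, that is, balls containing no arc or one unknotted arc. A \emph{bridge sphere} of a piece $P$ is a sphere that cuts $(P,P\cap K)$ into two compression bodies on it.
\end{dfn}

Coning off the boundary spheres of $P$ turns $P\cap K$ into a graph $K_P\subset S^3$. We consider Morse positions of $K_P$ in which every vertex is a local extremum. A bridge sphere with $q$ punctures gives such a position with at most $q$ critical points on the edges. Conversely, raising the maxima and lowering the minima gives a bridge sphere. Its number of punctures is bounded in terms of the numbers of edges and critical points.

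\begin{pro}\label{pro:thin}
If every piece of some system has a bridge sphere with at most $q$ punctures, then $b(K)\le q2^qw$.
\end{pro}

\begin{proof}
Among all such systems with bridge spheres, minimize lexicographically the non-increasing list of the numbers of punctures of the bridge spheres. The minimizer has three properties.

First, every sphere of the system has at least $4$ punctures. Otherwise, as $K$ is prime, it bounds a trivial ball, and we can delete it with everything inside.

Second, no piece is a compression body on one of its boundary spheres. Otherwise we can delete that sphere and keep the bridge sphere of the adjacent piece. In particular no piece is a product.

Third, no bridge sphere $\Sigma$ has disjoint compressing discs $D,E$ in $P-K$ on opposite sides. Otherwise add to the system the spheres obtained by compressing along both. The spheres obtained by compressing along only $D$ or only $E$ are bridge spheres of the new pieces, and all have fewer punctures than $\Sigma$.

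We now apply a lemma of Casson and Gordon \cite[Lemma 1.1]{CG87} to the exterior of $K$ in a piece $P$. It says that, if $\partial P$ compresses, then some compressing disc meets $\Sigma$ in one circle and misses a complete disc system of each compression body. By the second property, the compression body containing the boundary of this disc has a non-empty disc system. This contradicts the third property. So the system is incompressible, and by Lemma \ref{lem:count} it has at most $2^qw$ pieces.

Finally, we glue the graphs $K_P$ together along their vertices. To glue two of them, move the relevant vertex of one to a pole of $S^3$ and remove a neighborhood of it. Insert the remaining tangle, turned over if necessary, in place of the relevant vertex of the other. The gluing map is realized by a braid, so no critical point is created. In the end $K$ has at most $q2^qw$ critical points.
\end{proof}

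\section{Convex hulls in drilled manifolds}\label{sec:hull}

We now drill closed geodesics and study the hull of a meridional graph in the result. We need three properties: the hull only depends on the geodesics it touches, its boundary has bounded area, and its boundary can be capped off to spheres.

\subsection{Drilling}

\begin{lem}\label{lem:drill}
Let $\ell\subset M$ be a primitive closed geodesic. There are a simple curve $\ell'$ close to $\ell$, a solid torus neighborhood $\mb{V}_\ell$ of $\ell'$ with arbitrarily small boundary area, and a complete negatively curved metric on $M-\ell'$ with the following properties. The metric is changed only in a compact subset of the interior of $N_1(\ell)$. Outside $\mb{V}_\ell$ it is $2$-bilipschitz to the hyperbolic metric and has curvature at most $-1/2$. Near $\ell'$ it is a hyperbolic cusp.
\end{lem}

\begin{proof}
Both steps are well known, see \cite{Can93} and \cite{Ago02}. First, near each self-crossing of $\ell$, separate the strands by small isometries. Extend this to a small perturbation of an immersed tube around $\ell$, push the metric forward, and interpolate with fixed cutoff functions. The new metric is smoothly close to the old one, and $\ell'$ is a simple geodesic with a hyperbolic neighborhood.

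In this neighborhood the metric is $dr^2+f(r)^2d\theta^2+g(r)^2dz^2$ with $f=\sinh$ and $g=\cosh$. Fix a small $r_0$ and let $\mb{V}_\ell=\{r\le r_0\}$. Redefine $f,g$ on $(-\infty,r_0]$ as positive functions with positive first and second derivatives that equal $e^r$ for $r\ll0$. The curvatures $-f''/f$, $-g''/g$, $-f'g'/fg$ are negative.
\end{proof}

Let $\mc{L}$ be a finite family of primitive closed geodesics with disjoint 1-neighborhoods. Fix one such modification for each member, so that the tori $\partial\mb{V}_\ell$ have very small total area. For $L\subset\mc{L}$, let $M_L\subset S^3$ be the result of drilling the members of $L$. It has finite volume and pinched negative curvature. By Thurston's theorem it also has a finite volume hyperbolic metric, which we may take bilipschitz to the given one.

\begin{dfn}[Drilled Hull]
Let $U$ be a straight meridional graph disjoint from the 1-neighborhoods of the members of $\mc{L}$. Let $H_L$ be the image of $\pi_1(U)$ in $\pi_1(M_L)$, and let $\tilde U$ be the corresponding lift of $U$ to the universal covering of $M_L$. We denote by $\tilde C_L$ the closed convex hull of $\tilde U$ and by $I_L\subset M$ its image.
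\end{dfn}

In particular $I_\emptyset$ is the image of $\tilde C(U)$. Note that $\tilde C_L$ is also the hull of the vertices of $\tilde U$. We will repeatedly use that a closed, connected, locally convex subset of a Hadamard manifold is convex.

\begin{lem}\label{lem:local}
If $I_L$ misses $N_1(\ell)$ for every $\ell$ in the symmetric difference of $L$ and $L'$, then $I_{L'}=I_L$.
\end{lem}

\begin{proof}
The two metrics agree near $I_L$. So the map $\tilde C_L\to M_{L'}$ lifts to the universal covering and takes geodesics to geodesics. The lift is an isometric embedding onto a closed convex set containing a lift of $U$. By minimality of both hulls, this set is $\tilde C_{L'}$.
\end{proof}

By the Tameness and Covering Theorems \cite{Ago04,CG06,Can96}, either $H_L$ is geometrically finite in the hyperbolic metric of $M_L$, or a subgroup of index at most $2$ is the fiber group of a finite covering of $M_L$. Such a fiber has a puncture over each cusp, and its group has rank at most $2w-1$. This gives the following.

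\begin{lem}\label{lem:gf}
The group $H_L$ is geometrically finite if $|L|>2w$. It is also geometrically finite if $L\ne\emptyset$ and no non-trivial element of $H_L$ is conjugate into a cusp of $L$.
\end{lem}

\subsection{Area from above}

\begin{pro}\label{pro:area}
Suppose that $H_L$ is geometrically finite. Let $\Sigma_r$ be the boundary of the $r$-neighborhood of $\tilde C_L/H_L$ in the $H_L$-covering of $M_L$. For $r$ small, the part of $\Sigma_r$ outside the tori $\mb{V}_\ell$ has area at most $Cw$.

Cutting off the cusps of this neighborhood at any large depth gives a compact manifold $N_L$ with $\pi_1(N_L)=H_L$ and at most $w$ boundary components.
\end{pro}

We always take $r$ small and cut so deep that the new annuli and tori lie in the $\mb{V}_\ell$ or far out in the cusp of $K$.

\begin{proof}
\textbf{The ends.} In pinched negative curvature, the hull of a set lies in a uniform neighborhood of the union of the geodesics joining its points \cite[Section 2.5]{Bow}. By the Morse lemma, $\tilde C_L$ therefore lies in a bounded neighborhood of the hull of an $H_L$-orbit for the hyperbolic metric. So its part outside the horoballs covering the cusps of $M_L$ is $H_L$-cocompact.

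Take these horoballs hyperbolic and disjoint from $\tilde U$, and write one of them as $\{t\ge1\}$ in the upper half-space. By minimality, $\tilde C_L\cap\{t\ge1\}$ is the hull of $\tilde C_L\cap\{1\le t\le2\}$. The latter set is cocompact under the stabilizer of the horoball in $H_L$. According as this stabilizer has rank $0$, $1$, or $2$, for large $t$ the hull is empty, a possibly degenerate vertical slab, or everything.

So $N_L$ is compact and aspherical, with $b_1(N_L)\le w$. It is a ball or has no sphere in its boundary. Hence it has at most $w$ boundary components, and $\chi(\Sigma_r)=2\chi(N_L)\ge2-2w$.

\textbf{The area.} We argue as in \cite{Kle}. The surface $\Sigma_r$ is $C^{1,1}$, and its ends are equidistant from totally geodesic cusps. Let $0\le\kappa_1\le\kappa_2$ be its principal curvatures, which are defined almost everywhere. The Gauss equation and the Gauss--Bonnet formula give
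\[
\int_{\Sigma_r}|{\rm sec}|\le4\pi(w-1)+\int_{\Sigma_r}\kappa_1\kappa_2.
\]
The points whose nearest point on the hull is a vertex lie on at most $2w$ spheres of radius $r$. They contribute at most $8\pi w+o(1)$ to the last integral, as $r\to0$.

Let $-\beta^2$ be a lower curvature bound. We claim that $\kappa_1\le\beta^2r$ at almost every other point. Otherwise the neighborhood is locally supported there by a smooth surface with principal curvatures greater than $\beta^2r$ and less than $\kappa_1$. Move this surface inward by distance $r$. It has no focal points on the way, as it is less curved than the inscribed sphere of radius $r$. By the Riccati equation it stays strictly convex. It now supports the hull locally at a point that is not a vertex. So we can cut a small cap off the hull and keep it convex, against minimality.

For $r\le1/2$, flowing outward gives $\int_{\Sigma_r}\kappa_2\le2\,{\rm Area}(\Sigma_1)<\infty$. So these other points contribute $o(1)$. Since $|{\rm sec}|\ge1/2$ outside the $\mb{V}_\ell$, the area bound follows.
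\end{proof}

\subsection{Area from below}

\begin{lem}\label{lem:fat}
There is a universal $a_0>0$ such that the following holds for $r\le1/2$. Let $y\in\partial N_r(\tilde C_L)$, and suppose that $B(y,5)$ is hyperbolic and disjoint from $\tilde U$. Then $\partial N_r(\tilde C_L)\cap B(y,4)$ has area at least $a_0$.
\end{lem}

\begin{proof}
Let $x\in\tilde C_L$ be nearest to $y$ and let $B$ be the closed unit ball around $x$. The radial projection of $\tilde U$ to $\partial B$ lies in one component $E$ of $\tilde C_L\cap\partial B$. We claim that two points of $E$ make a right angle at $x$.

Otherwise, by connectedness, all angles are acute. So $E$ lies in the interior of a half-space $\Pi$ that misses $x$. Choose an open and closed subset $E'$ of $\tilde C_L\cap\partial B$ with $E\subset E'\subset{\rm int}(\Pi)$. Take the union of $\tilde C_L\cap B\cap\Pi$ and the part of $\tilde C_L-B$ projecting to $E'$. This set is closed, connected, and locally convex. It contains $\tilde U$ but not $x$, which is impossible.

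So the hull contains a right triangle with unit legs at $x$. Consider the unit ball tangent to $N_r(\tilde C_L)$ at $y$ from outside. Its concentric ball of radius $1/2$ contains a point $z$ at definite distance from the plane of the triangle. The triangle subtends a definite solid angle at $z$. Every segment from $z$ to the triangle crosses $\partial N_r(\tilde C_L)$ inside $B(y,4)$, at distance at least $1/2$ from $z$.
\end{proof}

\subsection{Capping off}

\begin{pro}\label{pro:cap}
There is an integer $p\le Cw$, depending only on $w$, such that the following holds whenever $H_L$ is geometrically finite. There is a finite union of singular spheres of total weight at most $p$ whose degree, suitably normalized, has these properties at every $v\in V$:
\begin{itemize}
\item It is zero if $N_1(v)$ misses the image of $N_L$.
\item It is positive if $N_1(v)$ is contained in the image of $N_L$.
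\end{itemize}
\end{pro}

\begin{proof}
Each loop of $U$ is homotopic in $N_L$ to a simple curve on an annulus or torus along which we cut a cusp over $K$. For each of these at most $w$ annuli and tori, attach a 2-handle or a solid torus killing the curve. The loops generate $H_L$, so the resulting manifold $N^+$ is simply connected. Hence $\partial N^+$ consists of spheres.

The curves map to meridians. So the map $N_L\to S^3$ extends to $N^+$, with the new parts mapping close to $K$ and with $\partial N^+$ meeting $K$ in at most $2w$ points. The degree of $\partial N^+$ at a point of $N_1(X)$ is the number of its preimages in $N_L$.

Apply (G2) to $\partial N^+$ outside the $\mb{V}_\ell$, and also to the tori $\partial\mb{V}_\ell$. By Proposition \ref{pro:area} and Markov's inequality, some $\psi$ moves all the $\mb{V}_\ell$ off $G$ and leaves at most $Cw$ intersections of $\partial N^+$ with $G$.
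\end{proof}

The integer $p$ is fixed from now on.

\section{Proof of Theorem \ref{thm:main2}}\label{sec:unlink}

The radius of a Margulis tube tends to infinity as the length of its core tends to zero. So Theorem \ref{thm:main2} follows from the next statement.

\begin{pro}\label{pro:unlink}
There is $R_*=R_*(w)$ such that the cores of the tubes of radius at least $R_*$ form an unlink in $S^3$.
\end{pro}

\begin{proof}
Suppose not. Repeatedly delete a component that bounds a disc disjoint from the remaining ones. We are left with a non-empty sublink $L$. By the Loop Theorem, its peripheral subgroups inject into $\pi_1(S^3-L)$. Define the \emph{depth} of a point to be its distance from $X$ if it lies in a tube of $L$, and zero otherwise.

\textbf{Claim.} There is $c_1=c_1(w)$ such that, if a straight meridional graph $U$ has depth at most $t\le R_*-c_1-10$, then $I_\emptyset$ has depth at most $t+c_1$.

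The group $H_L$ is generated by meridians of $K$, so it dies in $\pi_1(S^3-L)$. Hence it contains no non-trivial peripheral element of $L$, and it is geometrically finite by Lemma \ref{lem:gf}. Moreover, in the $H_L$-covering, each component of the preimage of a drilled tube is simply connected, and its depth levels are properly embedded planes.

If the compact connected manifold $N_L$ reaches depth $t+c_1$, then $\partial N_L$ has points at the depths $t+10,t+20,\dots$ up to $t+c_1$. The 4-balls around these points are embedded and disjoint. By Lemma \ref{lem:fat}, each contains area at least $a_0$ of $\partial N_L$. For $c_1$ large this contradicts Proposition \ref{pro:area}. So $I_L$ has depth at most $t+c_1$, and $I_\emptyset=I_L$ by Lemma \ref{lem:local}. The claim is proved.

Let $Y_0$ consist of the vertices and loops of a minimal carrier. Let $Y_{i+1}$ be obtained from $Y_i$ by adding the edge given by Lemma \ref{lem:chain}. This exhausts the carrier in fewer than $2w$ steps. We show by induction that there are $t_i=t_i(w)$ such that each component of $Y_i$ has length at most $t_i$ if it has no loop, and depth at most $t_i$ if it has one. We can take $t_0=0$.

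Use the notation of Lemma \ref{lem:chain}. If $U_j$ has no loop, then $\sigma_j$ is empty and $e_j$ has length at most $t_i+2c$. If $U_j$ has a loop, its hull has depth at most $t_i+c_1$. Furthermore $\sigma_j$ has depth at most $1$. Indeed, otherwise a non-trivial element of $H(U_j)$ would preserve a lift of a tube of $L$, and the hull would contain its axis. So $e_j$ has depth at most $t_i+c_1+c$. In all cases $t_{i+1}=4t_i+c_1+5c$ works.

If $R_*$ is large compared to $t_{2w}$, the claim applies at every step and to the whole carrier. But the hull of the carrier is $\mb{H}^3$, whose image contains $L$. This is a contradiction.
\end{proof}

\section{Balanced spheres}\label{sec:balanced}

The following is the main geometric ingredient of Theorem \ref{thm:main1}. The point is that the weight $p$ does not depend on $m$.

\begin{thm}\label{thm:balanced}
For all $w,m$ there is $s$ such that the following holds. For every $S\subset V$ with $|S|\ge s$, there is an embedded sphere of weight at most $p$ with at least $m$ vertices of $S$ on each side.
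\end{thm}

\begin{dfn}[Split Family]
A family of markers is \emph{$m$-split} if there is a finite union of singular spheres, of total weight at most $p$, with the following property. Its degree is zero at all vertices within distance $\rho$ of some $m$ members, and positive at all vertices within distance $\rho$ of $m$ other members.
\end{dfn}

\subsection{Filling a few geodesics at a time}

\begin{lem}\label{lem:sweep}
For all $R\ge\rho+10$ and $m$ there is $n_0=n_0(w,R,m)$ such that the following holds. Let $U$ be a straight meridional graph. Let $\mc{L}$ be a family of markers at distance more than $R+6$ from $U$ and more than $2R+12$ from each other. Then either $\mc{L}$ is $m$-split, or $I_\emptyset$ comes within distance $R$ of at most $n_0$ members.
\end{lem}

\begin{proof}
For $L\subset\mc{L}$ let $T(L)$ be the set of $\ell\in\mc{L}$ such that $I_L$ meets $N_R(\ell)$. Suppose that $|L|>2w$, so that $H_L$ is geometrically finite. Call $\ell$ \emph{irregular} if the image of $\partial N_L$ meets $N_R(\ell)$.

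For an irregular $\ell$, either a whole component of $\partial N_L$ lies over $N_R(\ell)$, or $\partial N_L$ has a point at distance exactly $R$ from $\ell$. The first case occurs at most $w$ times. In the second case, Lemma \ref{lem:fat} and the injectivity radius bound in (G1) give a definite amount of area of $\partial N_L$ over $N_{R+4}(\ell)$. By Proposition \ref{pro:area}, there are at most $d=d(w,R)$ irregular members.

If $\ell\in T(L)$ is regular, then $N_L$ contains a whole component of the preimage of $N_R(\ell)\cap M_L$. Since $N_L$ is compact, $\ell$ has not been drilled, and the image of $N_L$ contains $N_R(\ell)$. In particular $|T(L)\cap L|\le d$.

Put $J=m+d$ and $n_0=(J+1)d+m+2w$. We may assume $|\mc{L}|>n_0$. For $0\le j\le J$ define
\[
L_0=\mc{L},\qquad B_j=T(L_j)\cap L_j,\qquad L_{j+1}=L_j-B_j.
\]
Then $|B_j|\le d$ and $|L_{j+1}|>m+2w$. Lemma \ref{lem:local} gives $I_{B_j}=I_{L_j}$. If some $B_j$ is empty, then $T(\emptyset)=T(L_j)\subset\mc{L}-L_j$ has at most $jd$ members, and we are done.

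Suppose that no $B_j$ is empty. We claim that $T(L_J)$ meets every $B_i$. This is clear for $i=J$. For $i<J$, the set $T(B_i)=T(L_i)$ misses $B_J\subset L_{i+1}$, so $I_{B_i\cup B_J}=I_{B_i}$. If $T(B_J)=T(L_J)$ missed $B_i$, we would also have $I_{B_i\cup B_J}=I_{B_J}$. Then $T(L_J)=T(L_i)\supset B_i$, a contradiction.

So $T(L_J)$ has more than $m+d$ members, and the image of $N_{L_J}$ contains $N_R(\ell)$ for at least $m$ of them. It misses $N_{R-1}(\ell)$ for every $\ell\in L_{J+1}$. By Proposition \ref{pro:cap}, the family $\mc{L}$ is $m$-split.
\end{proof}

\subsection{Building the carrier}

\begin{lem}\label{lem:split}
For all $w,m$ there are $n,D$ such that every family of $n$ markers at mutual distance more than $D$ is $m$-split.
\end{lem}

\begin{proof}
Let $Y_0\subset Y_1\subset\cdots$ be the subgraphs of a minimal carrier used in Section \ref{sec:unlink}. Put
\[
R_i=\rho+10+(2w-i)(2c+6),\qquad D=2R_0+20.
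\]
Suppose that the family is not $m$-split, so that no subfamily is. We show by induction that $Y_i$ comes within distance $R_i+6$ of a number of members bounded in terms of $w,m$. This holds for $Y_0$, since its loops have length at most $2\pi$.

Assume it for $Y_i$. Discard those members and apply Lemma \ref{lem:sweep} to each component of $Y_i$. The images of their hulls come within distance $R_i$ of boundedly many members. By Lemma \ref{lem:chain}(3) and (G1), so do the segments $\sigma_1,\sigma_2$. The new edge lies within distance $2c$ of these sets, which completes the induction.

A last application of Lemma \ref{lem:sweep} shows that the image of the hull of the whole carrier meets boundedly many members. This image is $M$, so $n$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
Put $m'=(p+1)m+p$. By Lemmas \ref{lem:link} and \ref{lem:split}, for $s$ large there are edge-disjoint paths from distinct vertices of $S$ to the members of an $m'$-split family. The singular spheres meet at most $p$ of these paths. So their total degree is zero at $(p+1)m$ vertices of $S$ and positive at $(p+1)m$ others.

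Removing the edges met by the spheres cuts $G$ into at most $p+1$ components. Two of these components contain at least $m$ vertices of $S$ each and have different total degrees. So one of the singular spheres has different degrees on them. By Lemma \ref{lem:tower}, an embedded sphere of weight at most $p$ separates them.
\end{proof}

\section{Proof of Theorem \ref{thm:main1}}\label{sec:proof}

\subsection{Strategy}
In this section \emph{bounded} means bounded in terms of $w$. By Proposition \ref{pro:thin}, it suffices to find a system whose pieces have bridge spheres with boundedly many punctures. We first use Theorem \ref{thm:balanced} to find a system whose pieces meet boundedly many edges of $G$. We then show that these pieces come from a finite list, up to Dehn filling along deep tubes. Proposition \ref{pro:unlink} controls these fillings.

\subsection{Taut spheres}
The spheres given by Theorem \ref{thm:balanced} may cross each other. We deal with this by working with the following class.

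\begin{dfn}[Taut Sphere]
An embedded sphere $\Sigma$ is \emph{taut} if, for every embedded disc $D$ with $D\cap\Sigma=\partial D$, the curve $\partial D$ bounds a disc of weight at most $|D|$ in $\Sigma$.
\end{dfn}

A sphere that is not taut can be surgered into two spheres of smaller weight.

\begin{lem}\label{lem:taut}
Let $\Sigma$ be taut. Let $D$ be an embedded disc with $\partial D\subset\Sigma$ whose interior is transverse to $\Sigma$. Then $\partial D$ bounds a disc of weight at most $|D|$ in $\Sigma$.
\end{lem}

\begin{proof}
Among the discs of $\Sigma$ bounded by circles of $D\cap\Sigma$, choose $E$ of least weight and innermost. Every subdisc of $D$ bounded by such a circle contains an innermost one, so by tautness it has weight at least $|E|$. If $\partial E=\partial D$ we are done. Otherwise replace the subdisc of $D$ bounded by $\partial E$ with a push-off of $E$, and induct on the number of circles.
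\end{proof}

\subsection{The decomposition step}

\begin{pro}\label{pro:system}
There is a system in which every piece contains boundedly many vertices and has boundary of bounded total weight.
\end{pro}

\begin{proof}
Consider systems of taut spheres of weight at most $p$ that induce pairwise distinct non-trivial partitions of $V$. Let $n_q$ be the number of spheres of weight $q$. Choose a system $\mc{S}$ for which $(n_1,\dots,n_p)$ is lexicographically maximal.

Fix a piece $P$. Let $\mc{S}_q$ consist of the spheres of weight at most $q$. Let $P_q\supset P$ be the corresponding piece of $\mc{S}_q$, and let $\mc{E}_q$ be the set of edges meeting $P_q$. We say that a singular sphere is \emph{$(q,m)$-trivial} if it misses all but $m$ of the edges in $\mc{E}_q$ and its degree is constant mod $2$ on the union of these edges. Since $\mc{E}_q\subset\mc{E}_{q-1}$, a $(q-1,m)$-trivial sphere is $(q,m)$-trivial.

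\textbf{Claim.} For $q\le p$ there is $m_q$, depending only on $q$, such that every singular sphere of weight at most $q$ is $(q,m_q)$-trivial.

For $q=0$ this holds because $G$ is connected. For the inductive step we use the following consequence of Lemma \ref{lem:tower}.
\begin{itemize}
\item[$(*)$] If all embedded spheres of weight at most $q$ in an open set are $(q,m)$-trivial, then all singular spheres of weight at most $q$ in that set are $(q,(q+1)m+q)$-trivial.
\end{itemize}
Indeed, removing the edges met by a singular sphere leaves at most $q+1$ components of $G$. Two components that each contain more than $m$ edges of $\mc{E}_q$ must have the same degree.

\emph{Spheres in $P_q$.} Let $\Sigma\subset{\rm int}(P_q)$ be embedded, of weight $q$. If it is not taut, it is a sum of two lighter spheres and hence $(q,2m_{q-1})$-trivial. If it is taut, then by maximality it cannot be added to $\mc{S}_q$. So its partition of $V$ is trivial or is that of a member of $\mc{S}_q$. As $P_q$ lies on one side of that member, $\Sigma$ is $(q,2q)$-trivial. By $(*)$, the claim holds for singular spheres in $P_q$.

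\emph{Spheres crossing $\partial P_q$.} A sphere disjoint from $P_q$ has constant degree on it. So by $(*)$ it remains to treat an embedded sphere $\Sigma$ of weight $q$ that meets $\partial P_q$ transversally. For each circle $\gamma$ of intersection, choose discs $D_\gamma\subset\Sigma$ and $E_\gamma\subset\partial P_q$ of least weight bounded by $\gamma$. Lemma \ref{lem:taut} gives
\[
|E_\gamma|\le|D_\gamma|\le q/2.
\]
If the first inequality is strict for some $\gamma$, then $\Sigma$ is a sum of two lighter singular spheres and we are done. So assume that $|E_\gamma|=|D_\gamma|$ for all $\gamma$. Call $\gamma$ \emph{bisecting} if this weight is $q/2$.

The discs $D_\gamma$ of the non-bisecting circles are pairwise nested or disjoint, and they contain no bisecting circle. Replace each maximal one by $E_\gamma$. This changes $\Sigma$ by the singular spheres $D_\gamma\cup E_\gamma$. These have weight less than $q$, and at most $q$ of them have positive weight. Those of weight zero have constant degree on $G$.

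If there is no bisecting circle, the new sphere lies in $P_q$ or in one complementary ball. Otherwise the bisecting circles cut it into two discs of weight $q/2$ and some annuli of weight zero, each lying in $P_q$ or in one complementary ball. Replace each of these discs that lies in a complementary ball by the corresponding $E_\gamma$. An annulus in a complementary ball has both boundary circles on one sphere of $\partial P_q$. That sphere has weight at most $q$ and both circles are bisecting, so they cobound an annulus of weight zero on it. Replace the former annulus by the latter.

We obtain a singular sphere of weight $q$ in $P_q$. The last replacements only added mod $2$ cycles contained in complementary balls, and these have constant degree on ${\rm int}(P_q)$. So, up to a constant mod $2$, the degree of $\Sigma$ on $G\cap{\rm int}(P_q)$ is the sum of the degrees of at most $q+1$ spheres that we have already treated. This proves the claim.

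If $\mc{E}_p$ were very large, it would contain many disjoint edges. Apply Theorem \ref{thm:balanced}, with $m=m_p+p+1$, to a set formed by one endpoint of each. This gives a sphere of weight at most $p$ that is not $(p,m_p)$-trivial, a contradiction.

So $P=P_p$ meets boundedly many edges, and hence contains boundedly many vertices. For each complementary ball of $P$, some edge has exactly one endpoint in the ball, and this edge meets $P$. Thus $\partial P$ has boundedly many components.
\end{proof}

\subsection{The finiteness step}
Fix a bound $a=a(w)$ for both quantities in Proposition \ref{pro:system}. The bound survives the following moves:
\begin{itemize}
\item Isotopies that avoid $V$ and remove intersections with $G$.
\item Surgeries along discs disjoint from $G\cup K$.
\item Deleting a sphere that bounds a ball without vertices, together with everything inside.
\end{itemize}
So, by the usual normalization procedure, we may assume that the system is normal in $X$. We may also assume that it meets each tube, and the exterior of $K$ in $\mb{T}_K$, in an incompressible surface all of whose components meet $\partial X$. By the classification of such surfaces, each component in a tube or in $\mb{T}_K$ is either a meridian disc or a boundary parallel disc or annulus. In $\mb{T}_K$, the meridian discs meet $K$ once and the parallelisms avoid $K$.

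Choose $R=R(w)\ge R_*$ so large that the meridian of a tube of radius at least $R$ is not represented by a normal curve of weight at most $a$. Call these tubes \emph{deep}. A deep tube contains no meridian disc of the system. We isotope its core inside it to be disjoint from the system and from the regions of parallelism. On the other tubes and on $\mb{T}_K$, the meridian has bounded length, so it is represented by an edge path of bounded length.

For a piece $P$, let $P^\circ$ be the exterior in $P$ of the deep cores that it contains.

\begin{lem}\label{lem:finite}
The pair $(P^\circ,P\cap K)$ is homeomorphic to a member of a finite list that depends only on $w$.
\end{lem}

\begin{proof}
The normal discs cut $P\cap X$ into cells, each containing a vertex or having a normal disc as a face. So there are boundedly many cells, and $P\cap X$ has finitely many combinatorial types.

The rest of $P$ consists of boundedly many balls and solid tori $W$, lying in the tubes and in $\mb{T}_K$. Each is attached along a subsurface $F_W=W\cap\partial X$ made of faces of cells. The rest of $\partial W$ consists of discs and annuli. So attaching a collar of each $\partial W$ gives finitely many types again. It remains to fill in the interiors.

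A ball $W$ is filled in uniquely, as it meets $K$ in at most one unknotted arc. If $W$ contains a deep core there is nothing to fill in. Any other solid torus $W$ is disjoint from $K$ or has $K$ as its core, so the filling is determined by its meridian slope $\mu$. There are two cases.

\emph{Case $\partial W-F_W$ contains an annulus.} Twists along this annulus do not change the result. So it is enough to bound the intersection number of its core with $\mu$. If $W$ lies in a region of parallelism, this number is $1$. Otherwise it is the intersection number of a normal curve of weight at most $a$ with an edge path of bounded length.

\emph{Case $\partial W-F_W$ consists of discs.} Then $\mu$ is the meridian of the ambient solid torus. Reroute its edge path along $\partial F_W$ wherever it leaves $F_W$. This represents $\mu$ by a path of bounded length in $F_W$, and there are finitely many of these.
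\end{proof}

\subsection{The Dehn filling step}
Cone off the boundary spheres of $P^\circ$. By Proposition \ref{pro:unlink}, we obtain the exterior of an unlink, and it contains the graph $K_P$.

For each of the finitely many pairs that occur, fix an identification of this manifold with the exterior of a standard unlink, whose components bound disjoint horizontal discs. Fix also a Morse position of the graph with no vertex or critical point at the heights of the discs.

The pair $(S^3,K_P)$ is obtained from this model by a Dehn filling that yields $S^3$. For homological reasons, each filling slope has the form $1/k$ with $k\in\mb{Z}$. So the filling amounts to twisting along the horizontal discs. This inserts braids into the graph and creates no critical points.

Therefore every piece has a bridge sphere with at most $q$ punctures, for some $q=q(w)$. Proposition \ref{pro:thin} gives $b(K)\le q2^qw$, which proves Theorem \ref{thm:main1}. \qed

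\end{document}
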